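\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\e}{{\rm e}}
\newcommand{\one}{\mathbf 1}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\lmax}{\ell_{\max}}
\newcommand{\pto}{\stackrel{\P}{\longrightarrow}}
\newcommand{\eqd}{\stackrel{d}{=}}
\newcommand{\head}[1]{\medskip\noindent{\bf #1.}}
\newcommand{\step}[1]{\smallskip\noindent{\it #1.}}

\begin{document}
\title{Counting long cycles in scale-free\\ and other sparse random graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
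The average number of long cycles in a scale-free random graph is governed by rare samples. We determine the number of $k$-cycles in a typical sample on $n$ vertices, up to a factor $\e^{o(k)}$. For $k$ proportional to $n$ we prove the cavity formula that Marinari, Monasson and Semerjian predicted in 2006. The proof covers rank-1 inhomogeneous random graphs, Erd\H{o}s--R\'enyi graphs and uniform graphs with given degrees, and it allows infinite variance. For power-law weights with exponent $\tau\in(2,3)$ we show that one scaling function describes all lengths $\log n\ll k\ll n$, with a crossover at $k\asymp n^{(3-\tau)/2}$.
\end{abstract}

\section{Introduction}\label{sec:intro}

We count the long cycles in a typical sample of a sparse random graph. Here a cycle is long if its length $k$ grows with the number of vertices $n$, possibly in proportion to $n$.

Our main model is the rank-1 inhomogeneous random graph. Its vertices carry independent weights $H_1,\dots,H_n$, distributed as a random variable $H\ge1$ with mean $\mu$. Given the weights, the edges are independent, and $ij$ is present with probability
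\begin{equation}\label{eq:p}
p(H_i,H_j)=\min\Big\{\frac{H_iH_j}{\mu n},1\Big\}.
\end{equation}
Constant weights $H=c$ give the Erd\H{o}s--R\'enyi graph $G(n,c/n)$. The basic scale-free example is
\begin{equation}\label{eq:pl}
\P(H>h)=h^{-\alpha},\quad h\ge1,\qquad \alpha=\tau-1,\quad \tau\in(2,3).
\end{equation}
Let $N_k$ be the number of $k$-cycles. Janssen, van Leeuwaarden and Shneer \cite{JLS} found the asymptotics of the average $C_k(n)=\E N_k$ for fixed $k$ under \eqref{eq:pl}. Our goal is to find the random variable $N_k^{1/k}$, up to a factor $1+o(1)$, when $k$ is large. A short calculation shows why averages do not suffice.

\head{Averaging over the weights} Assume \eqref{eq:pl}, and let
\[
\Lambda=n(\mu n)^{-\alpha/2}=\mu^{(1-\tau)/2}n^{(3-\tau)/2}
\]
be the expected number of weights above $\sqrt{\mu n}$. The variables $r_i=nH_i^{-\alpha}$ are uniform on $(0,n]$, and
\begin{equation}\label{eq:w}
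p(H_i,H_j)=w(r_i/\Lambda,r_j/\Lambda),\qquad w(r,s)=\min\{1,(rs)^{-1/\alpha}\}.
\end{equation}
With $(n)_k=n(n-1)\cdots(n-k+1)$ we get
\begin{equation}\label{eq:mean}
C_k(n)=\frac{(n)_k}{2k\,n^k}\,\Lambda^k\int_{(0,n/\Lambda]^k}w(s_1,s_2)\cdots w(s_k,s_1)\,ds_1\cdots ds_k .
\end{equation}
The kernel $w$ satisfies
\begin{equation}\label{eq:eigen}
\int_0^\infty w(r,s)s^{-1/2}\,ds=\lambda r^{-1/2},\qquad \lambda=\frac4{3-\tau}.
\end{equation}
Bounding $w(s_k,s_1)$ by $(n/(\Lambda s_k))^{1/2}$ and integrating over $s_k,\dots,s_1$ in turn gives
\begin{equation}\label{eq:first}
C_k(n)\le 2n(\lambda\Lambda)^{k-1}.
\end{equation}
For even $k$, the integral in \eqref{eq:mean} is at least the $k$th power of the norm of $w$ on $L^2(0,n/\Lambda)$. This norm is at least $\lambda-o(1)$, as the test function $s^{-1/2}$ on $[1/K,K]$ shows for large $K$. Hence $C_k(n)^{1/k}\sim\lambda\Lambda$ for even $k$ with $\log n\ll k\ll n$. However, a graph with at most $\mu n$ edges has at most $(\e\mu n/k)^k$ cycles of length $k$. For large $k$ the average is therefore far above the typical count.

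\head{Main contributions} We work with systems of disjoint long paths, which are easier to count than cycles, and we use a few reserved edges to join such a system into one cycle of prescribed length. This leads to the following results.
\begin{enumerate}
\item In Section~\ref{sec:linear} we solve the distributional equation on which Marinari, Monasson and Semerjian \cite{MMS,MS} based their prediction. Theorem~\ref{thm:cavity} shows that it has exactly one nonzero solution above an explicit threshold, and none otherwise.
\item Our main result, Theorem~\ref{thm:linear}, proves the prediction: if $k/n\to\rho$, then $n^{-1}\log N_k$ converges in probability to the cavity entropy $\sigma(\rho)$, for every $\rho$ in the interior of the predicted range. This holds for the model \eqref{eq:p}, including $G(n,c/n)$ for every $c>1$, and for uniform graphs with given degrees. It also gives the exponential growth rate of the total number of cycles.
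\item In Section~\ref{sec:sub} we treat all lengths $\log n\ll k\ll n$ under \eqref{eq:pl}. Theorem~\ref{thm:sub} states that $N_k^{1/k}\sim\Lambda\Psi(k/\Lambda)$ for a scaling function $\Psi$. The rate $\lambda\Lambda$ of the average is typical for $k\ll\Lambda$. For $k\gg\Lambda$ it is replaced by an explicit multiple of $(n/k)^{(3-\tau)/(\tau-1)}$.
\end{enumerate}

\head{Relation with other work} Subgraphs of fixed size in scale-free graphs are studied in \cite{JLS,HLS,SHL}, and their large deviations in \cite{MSZ}. Bianconi and Marsili \cite{BM} computed average numbers of cycles of all lengths under a cutoff on the degrees. The typical number of cycles of linear length was predicted in \cite{MMS,MS} by the non-rigorous replica-symmetric cavity method, for degree distributions with all moments finite. To our knowledge this prediction had been proved only for random regular graphs \cite{RW,Janson,Garmo}, where typical and average counts have the same growth rate and the second moment method applies. Marinari and Semerjian \cite{MS} argue that this method fails as soon as the degrees fluctuate. The existence of long cycles, as opposed to their number, has a large literature; see \cite{AKS,AF,An}.

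The partition function and the recursion that we use come from \cite{MMS,MS}, apart from a small weight for the ends of paths. Deducing a free energy from decay of correlations on trees is a well-known strategy \cite{BGKNT,DM,BLS,Salez}. For matchings and related constraints \cite{BLS,Salez} the recursion is monotone, whereas for cycles it is not. Wagner \cite{Wagner} found zero-free regions for partition functions with general degree constraints. Lemma~\ref{lem:convex} is an analogue of Vontobel's concavity theorem for the Bethe permanent \cite{Von}, and \eqref{eq:transport} is a case of the mass transport principle \cite{AL}. Reserving edges is the classical sprinkling method, which we combine with the depth-first search argument of \cite{BKS}.

\section{Asymptotics for linear lengths}\label{sec:linear}

We write whp for ``with probability tending to one as $n\to\infty$''. For a random variable $D$ on $\{0,1,\dots\}$ with mean $\mu\in(0,\infty)$, define $D^*$ and $\nu$ by
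\[
\P(D^*=j)=(j+1)\P(D=j+1)/\mu,\qquad \nu=\E D^*.
\]
We call $D$ \emph{admissible} if $\E[D\log(1+D)]<\infty$ and $1<\nu\le\infty$. In particular $\P(D\ge3)>0$. We write $D_j\Rightarrow D$ if both the distributions and the means converge. In that case $D_j^*\to D^*$ in distribution and $\liminf\nu_j\ge\nu$.

We consider two models for a graph $G=G_n$ on $n$ vertices.
\begin{itemize}
\item[(A)] The graph \eqref{eq:p}, with $H\ge1$, $\P(H>1)>0$ and $\E[H\log H]<\infty$. Here $D$ is Poisson with random mean $H$, which is admissible.
\item[(B)] A uniformly random simple graph with a given degree sequence, such that the degree $D_n$ of a uniform vertex satisfies $D_n\Rightarrow D$ with $D$ admissible.
\end{itemize}
We say that $G_n$ has \emph{local limit} $D$ if two convergences hold in probability. First, its average degree tends to $\mu$. Second, for each $r$, the empirical distribution of its balls of radius $r$ tends to the law of the first $r$ generations of the Galton--Watson tree with offspring $D$ at the root and $D^*$ elsewhere. Models (A) and (B) have local limit $D$, and so does the configuration multigraph with degrees as in (B); see \cite[Chapters 3 and 4]{vdH} and \cite{BR}.

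Let $G^\Delta$ be obtained from $G$ by deleting all edges at vertices of degree above $\Delta$. If $G$ has local limit $D$, then $G^\Delta$ has local limit $D^\Delta={\rm Bin}(D\one_{\{D\le\Delta\}},\P(D^*<\Delta))$, and $D^\Delta\Rightarrow D$ as $\Delta\to\infty$.

\subsection{The cavity equation}

For $u>0$ and $x=(x_1,\dots,x_d)\in[0,\infty)^d$, put
\[
e_1(x)=\sum_ix_i,\qquad e_2(x)=\sum_{i<j}x_ix_j,\qquad T_u(x)=\frac{u\,e_1(x)}{1+u\,e_2(x)} .
\]
The cavity equation for the law of a random variable $X\in[0,\infty)$ is
\begin{equation}\label{eq:rde}
X\eqd T_u(X_1,\dots,X_{D^*}).
\end{equation}
Throughout, the $X_i$ are independent copies of $X$, independent of $D$ and $D^*$. A solution is \emph{nonzero} if $\P(X>0)>0$. With a solution we associate the numbers
\begin{align}
\phi&=\E\log\big(1+u\,e_2(X_1,\dots,X_D)\big)-\frac\mu2\,\E\log(1+X_1X_2),\label{eq:phi}\\
\ell&=\frac\mu2\,\E\,\frac{X_1X_2}{1+X_1X_2}.\label{eq:ell}
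\end{align}

\begin{thm}[Solution of the cavity equation]\label{thm:cavity}
Let $D$ be admissible. Equation \eqref{eq:rde} has exactly one nonzero solution if $u>1/\nu$, and none if $u\le1/\nu$. Let $X(u)$ be this solution in the first case and $0$ in the second, and let $\phi(u),\ell(u)$ be the associated numbers.
\begin{itemize}
\item[\rm(i)] The function $\ell$ is a continuous increasing bijection from $(1/\nu,\infty)$ onto an interval $(0,\lmax)$ with $\lmax\le1$, and $\phi(u)=\int_0^u\ell(s)\,ds/s$.
\item[\rm(ii)] For fixed $u$, both $\ell(u)$ and $\phi(u)$ are continuous under convergence $D_j\Rightarrow D$ of admissible laws.
\end{itemize}
\end{thm}

The proof is in Section~\ref{sec:prooflinear}. The theorem lets us define a continuous function $\sigma$ on $(0,\lmax)$ by
\begin{equation}\label{eq:sigma}
\sigma(\ell(u))=\phi(u)-\ell(u)\log u,\qquad u>1/\nu .
\end{equation}

\subsection{The number of cycles}

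\begin{thm}[Asymptotics for cycles of linear length]\label{thm:linear}
In models {\rm(A)} and {\rm(B)}, if $k/n\to\rho\in(0,\lmax)$, then
\begin{equation}\label{eq:main}
\frac1n\log N_k\pto\sigma(\rho).
\end{equation}
If $\rho>\lmax$, then whp $N_k=0$ for all $k\ge\rho n$. Moreover, $n^{-1}\log\sum_kN_k\pto\phi(1)$, and the length of a uniformly chosen cycle, divided by $n$, tends to $\ell(1)$ in probability.
\end{thm}

\begin{remark}
After the substitution $y=X/\sqrt u$, equations \eqref{eq:rde}--\eqref{eq:sigma} are those of \cite{MS}. For $c$-regular graphs $X(u)$ is constant, and one recovers the known entropy
\[
\sigma(\rho)=-(1-\rho)\log(1-\rho)+(c/2-\rho)\log(1-2\rho/c)+\rho\log(c-1).
\]
We make no claim at the endpoint $\rho=\lmax$. In particular we do not count Hamilton cycles.
\end{remark}

The proof has two further ingredients, both established in Section~\ref{sec:prooflinear}. Let $\cF(G)$ be the family of edge sets of $G$ with maximum degree at most two. (In a multigraph we ignore loops.) For $F\in\cF(G)$, let $v(F)$ be the number of vertices that $F$ covers, and $b(F)$ the number of vertices of degree one in $F$. Thus $v(F)=|F|+b(F)/2$. For $0<\eps\le1$ define
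\[
Z_G(u,\eps)=\sum_{F\in\cF(G)}u^{v(F)}\eps^{b(F)}.
\]

\begin{prop}\label{prop:Z}
Let $G$ have an admissible local limit $D$, and let $u,\delta>0$. For every sufficiently small $\eps>0$, whp $|n^{-1}\log Z_G(u,\eps)-\phi(u)|\le\delta$.
\end{prop}

\begin{lem}\label{lem:join}
For $\eta,\zeta\in(0,1/10)$ there is $L_0$ with the following property. Let $P$ be the path $1,2,\dots,M$, and let $R$ be a uniformly random matching with $\lceil\eta M\rceil$ edges on $\{1,\dots,M\}$. Each of the following holds with probability $1-o(1)$ as $M\to\infty$, uniformly in the integers $L\in[L_0,M^{2/3}]$ and $k\in[M/2,(1-\zeta)M]$.
\begin{itemize}
\item[\rm(i)] For every $P'$ obtained from $P$ by deleting at most $\zeta M/L$ edges, $P'\cup R$ contains a path with at least $(1-6\zeta)M$ edges of $P'$ and at most $M/L$ other edges.
\item[\rm(ii)] $P\cup R$ contains a $k$-cycle with all but two of its edges in $P$.
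\end{itemize}
\end{lem}

\head{Proof of Theorem \ref{thm:linear}}

\step{Step 1: upper bounds} We have $\sum_kN_ku^k\le Z_G(u,\eps)$ for every $\eps$. So Proposition~\ref{prop:Z} gives, for all fixed $u,\delta>0$,
\begin{equation}\label{eq:upper}
\sum_kN_ku^k\le\e^{n(\phi(u)+\delta)}\quad\text{whp}.
\end{equation}
Choosing $u$ with $\ell(u)=\rho$ yields the upper bound in \eqref{eq:main}. For $u\ge1$ we have $\phi(u)\le\phi(1)+\lmax\log u$. If $\rho>\lmax$, a large $u$ therefore gives $\sum_{k\ge\rho n}N_k<1$ whp. Since $\phi'(1)=\ell(1)$, the last sentence of the theorem follows from \eqref{eq:main} at $\rho=\ell(1)$ and from \eqref{eq:upper} at $u=1$ and $u=\e^{\pm s}$ with $s$ small. It remains to prove the lower bound in \eqref{eq:main}.

\step{Step 2: systems of long paths} Let $G$ have an admissible local limit, and let $u>1/\nu$ and $\delta>0$. We claim that whp at least $\exp\{n(\sigma(\ell(u))-\delta)\}$ sets $F\in\cF(G)$ satisfy
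\begin{equation}\label{eq:goodF}
\big||F|-\ell(u)n\big|\le\delta n,\qquad F\text{ has at most $\delta n$ components}.
\end{equation}
Let $\delta'>0$. The sets with $b(F)>\delta'n$ contribute at most $2^{-\delta'n}Z_G(u,2\eps)$ to $Z_G(u,\eps)$. For $s>0$, those with $\pm(v(F)-\ell(u)n)>\delta'n$ contribute at most
\[
\e^{\mp s\ell(u)n-s\delta'n}Z_G(u\e^{\pm s},\eps).
\]
We have $\phi(u\e^{\pm s})=\phi(u)\pm s\ell(u)+o(s)$. Take first $s$ and then $\eps$ small. By Proposition~\ref{prop:Z}, whp all three contributions are exponentially smaller than $Z_G(u,\eps)$, and $Z_G(u,\eps)\ge\e^{n(\phi(u)-\delta')}$. Each remaining $F$ has weight at most $\exp\{n(\ell(u)\log u+\delta'|\log u|)\}$ and has at most $\delta'n$ path components. It has $o(n)$ cycle components, since for each fixed $r$ only $o(n)$ vertices of $G$ lie on cycles shorter than $r$. A small $\delta'$ gives the claim.

\step{Step 3: model {\rm(A)}} Fix a small $\zeta>0$, and take $u$ with $\ell(u)=\rho+20\zeta$. Since $p(H_i,H_j)\ge1/(\mu n)$, for small $\eta_0>0$ we can arrange that $G\supseteq G_0\cup R_1\cup R_2$. Here $G_0$ has edge probabilities $(1-2\eta_0)p(H_i,H_j)$, and $R_1,R_2$ are copies of $G(n,\eta_0/(\mu n))$, independent of each other and of $G_0$. The local limit of $G_0$ is ${\rm Bin}(D,1-2\eta_0)$. By Theorem~\ref{thm:cavity}(ii) and Step 2, we can fix $\eta_0$ so that the following holds for every $\delta>0$. Whp $\cF(G_0)$ contains a family $\cF_0$ of sets $F$, each with at most $\delta n$ components, such that
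\begin{equation}\label{eq:F0}
|\cF_0|\ge\e^{n(\sigma(\rho+20\zeta)-2\zeta)},\qquad \rho+18\zeta\le|F|/n\le\rho+22\zeta\quad(F\in\cF_0).
\end{equation}

Condition on $G_0$ and fix $F\in\cF_0$. List its $M=v(F)$ vertices component by component, in their order along each path or cycle. The graph induced by $R_1$ on these vertices has whp at least $\eta M$ isolated edges, where $\eta>0$ depends only on $\eta_0,\mu,\rho$. By symmetry, a random choice of $\lceil\eta M\rceil$ of them is a uniform matching. Take $L=L_0(\eta,\zeta)$ and $\delta=\zeta\rho/(2L)$. Then Lemma~\ref{lem:join}(i) gives whp a path in $G_0\cup R_1$ on these vertices with at least $(1-6\zeta)M$ edges of $F$. Its length is between $(\rho+10\zeta)n$ and $(\rho+25\zeta)n$. Lemma~\ref{lem:join}(ii), applied in the same way to this path and $R_2$, gives whp a $k$-cycle $C$ of $G$ with $|C\triangle F|=O(\zeta n)$.

The failure probability is $o(1)$ uniformly in $F$. By Markov's inequality, whp at least half of the sets in $\cF_0$ produce a cycle. Whp $G$ has at most $\mu n$ edges, and then one cycle is produced by at most $\exp\{O(\zeta\log(1/\zeta))n\}$ sets. Letting $\zeta\to0$ in \eqref{eq:F0} proves the lower bound.

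\step{Step 4: model {\rm(B)}} Given the edges at vertices of degree above $\Delta$, the graph $G^\Delta$ is uniform among simple graphs with its degrees. These degrees are bounded, so the corresponding configuration multigraph is simple with probability bounded away from zero. It therefore suffices to count cycles in this multigraph, which we call $G_2$. We first describe how to reserve edges.

Let $\Gamma$ be a configuration multigraph with bounded degrees and an admissible local limit. Break each edge into two free half-edges, independently with probability $\eta_0$, and call what remains $\Gamma'$. Given the set of free half-edges, their pairing and the pairing that defines $\Gamma'$ are independent and uniform. A \emph{port} is a vertex that has degree two in $\Gamma'$ and has a free half-edge. We designate one free half-edge at each port. The fraction of vertices that are ports converges to a positive constant, which tends to zero with $\eta_0$.

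Discard the cycles of $\Gamma'$ that consist of ports only; these contain $o(n)$ vertices. Replace every maximal path whose interior vertices are ports by a single edge, and keep the ports as isolated vertices. Call the result $\Gamma''$. For any nonnegative integers $(s_e)$ with sum $s$, there are exactly $2^ss!$ ways to insert $s$ given ports into $\Gamma''$ with $s_e$ of them on the edge $e$. This has two consequences. First, given its degrees, $\Gamma''$ is a configuration multigraph, and its local limit tends to that of $\Gamma$ as $\eta_0\to0$. Second, given $\Gamma''$, all vectors $(s_e)$ with the same sum are equally likely.

Now condition on $\Gamma''$ and choose at least $\rho n$ of its edges. Lay them end to end as an abstract path, reinsert their ports, and number the interior positions $1,\dots,M$. Given $M$, the ports occupy a uniformly random set of positions, whose size is whp of order $n$. The independent pairing of the free half-edges then whp joins order $n$ pairs of their designated half-edges, and it is symmetric in these ports. Hence whp $\Gamma$ supplies a uniform matching with $\lceil\eta M\rceil$ edges on $\{1,\dots,M\}$, where $\eta>0$ depends only on $\eta_0$, $\rho$ and the local limit.

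Put $G_1=G_2''$ and $G_0=G_1''$. Take $\Delta$ large and $\eta_0$ small, so that whp there are at most $\zeta n$ ports in total and \eqref{eq:F0} holds for $G_0$. For $F\in\cF_0$, lay the edges of $F$ end to end, component by component, and reinsert the ports of $G_1$. Let $P'$ omit the two edges at each junction between components. Lemma~\ref{lem:join}(i), which holds for all $P'$ at once, gives whp a path in $G_1$. Next reinsert the ports of $G_2$ into this path and apply Lemma~\ref{lem:join}(ii). We obtain whp a $k$-cycle of $G_2$ that differs in $O(\zeta n)$ edges from the subdivided copy of $F$. That copy determines $F$, so we conclude as in Step 3. \qed

\section{Asymptotics for sublinear lengths}\label{sec:sub}

We return to the power law \eqref{eq:pl}. A cycle of length $k=t\Lambda$ will be described by the empirical distribution of the pairs $(r_i/\Lambda,r_j/\Lambda)$ along its edges. A \emph{step density} is a probability density $q$ on a square $(0,K]^2$ that is constant on each rectangle $I_a\times I_b$, for some partition of $(0,K]$ into finitely many intervals $I_a$. For $t\ge0$, let $\cQ_t$ be the set of step densities whose two marginals equal one function $\bar q$ with $t\bar q\le1$. Put $\chi(z)=\int_0^1\log(1-yz)\,dy$ and
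\begin{align}
\cE_t(q;w)&=\iint q(r,s)\Big[\log\frac{w(r,s)\bar q(r)}{q(r,s)}+\chi(t\bar q(r))\Big]dr\,ds,\label{eq:E}\\
\Psi(t)&=\sup_{q\in\cQ_t}\exp\cE_t(q;w).\label{eq:Psi}
\end{align}
The logarithm in \eqref{eq:E} counts walks. The term $\chi$ is the cost of never revisiting a vertex.

\begin{thm}[Asymptotics for cycles of sublinear length]\label{thm:sub}
In the model \eqref{eq:p} with weights \eqref{eq:pl}, if $k/\log n\to\infty$ and $k/n\to0$, then
\[
\frac{N_k^{1/k}}{\Lambda\,\Psi(k/\Lambda)}\pto1 .
\]
\end{thm}

Both ends of the scaling function can be computed.

\begin{prop}\label{prop:Psi}
The function $\Psi$ is positive, continuous and nonincreasing on $[0,\infty)$, with
\[
\Psi(0)=\frac4{3-\tau},\qquad \lim_{t\to\infty}t^{\frac{3-\tau}{\tau-1}}\Psi(t)=\kappa:=\frac1\e\Big(\frac{\e\pi\alpha/2}{\sin(\pi\alpha/2)}\Big)^{2/\alpha}.
\]
\end{prop}

The two proofs are in Section~\ref{sec:proofsub}. Together they give, with ratios tending to one in probability,
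\begin{equation}\label{eq:regimes}
N_k^{1/k}\sim
\begin{cases}
\dfrac4{3-\tau}\,\mu^{(1-\tau)/2}\,n^{(3-\tau)/2},& \log n\ll k\ll n^{(3-\tau)/2},\\[3mm]
\dfrac\kappa\mu\,\Big(\dfrac nk\Big)^{(3-\tau)/(\tau-1)},& n^{(3-\tau)/2}\ll k\ll n .
\end{cases}
\end{equation}

\begin{remark}
The first line of \eqref{eq:regimes} is the growth rate in the formulas of \cite{JLS} for $C_k(n)$. The second line connects to Theorem~\ref{thm:linear}. Applying both theorems with $k/n$ tending to zero sufficiently slowly gives
\[
\sigma(\rho)=\rho\Big(\frac{3-\tau}{\tau-1}\log\frac1\rho+\log\frac\kappa\mu+o(1)\Big)\quad\text{as }\rho\downarrow0 .
\]
\end{remark}

\section{Remaining proofs for linear lengths}\label{sec:prooflinear}

We start with three elementary facts. First, put $x^-=e_1(x)-\max_ix_i$. From $2e_2=\sum_ix_i(e_1-x_i)$ we get $e_2\ge e_1x^-/2$. Separating the largest coordinate gives $e_2\le e_1x^-$. Hence, for $x\ne0$,
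\begin{equation}\label{eq:Tbounds}
\frac1{u\,e_1(x)}+\frac{x^-}2\le\frac1{T_u(x)}\le\frac1{u\,e_1(x)}+x^- .
\end{equation}

Second, let $A$ be a random set of indices that is empty with weight $1$ and equals the pair $\{i,j\}$ with weight $ux_ix_j$. With $\hat x_i=T_u((x_j)_{j\ne i})$,
\begin{equation}\label{eq:m}
m_i:=\P(i\in A)=\frac{x_i\hat x_i}{1+x_i\hat x_i},\qquad \sum_im_i=\frac{2u\,e_2(x)}{1+u\,e_2(x)}\le2 .
\end{equation}

Third, suppose that a random vector satisfies $\xi\eqd T(\xi_1,\dots,\xi_{D^*})$ for a symmetric map $T$. Put $\hat\xi_i=T((\xi_j)_{j\le D,\,j\ne i})$. By the definition of $D^*$, for every nonnegative or integrable $\psi$,
\begin{equation}\label{eq:transport}
\E\sum_{i=1}^D\psi(\xi_i,\hat\xi_i)=\mu\,\E\,\psi(\xi_1,\xi_2).
\end{equation}
This vanishes if $\psi$ is integrable and antisymmetric. By \eqref{eq:m} and \eqref{eq:transport}, every solution of \eqref{eq:rde} has
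\begin{equation}\label{eq:ell2}
\ell=\E\,\frac{u\,e_2(X_1,\dots,X_D)}{1+u\,e_2(X_1,\dots,X_D)}\le1 .
\end{equation}

The next inequality replaces monotonicity of the recursion.

\begin{lem}\label{lem:contract}
For $d\ge2$ and $x\in(0,\infty)^d$ we have $\sum_i|\partial\log T_u/\partial\log x_i|<1$.
\end{lem}
\begin{proof}
Put $a_i=x_i/e_1$, $c_i=x_i(e_1-x_i)/e_2$ and $z=ue_2/(1+ue_2)\in(0,1)$. The $i$th derivative equals
\[
a_i-zc_i=(1-z)a_i-z(c_i-a_i).
\]
Since $e_2<x_i(e_1-x_i)+(e_1-x_i)^2=e_1(e_1-x_i)$, we have $c_i>a_i$. The derivative is thus a difference of two positive numbers, and its absolute value is less than their sum. Finally, $\sum_ia_i=\sum_i(c_i-a_i)=1$.
\end{proof}

For $x\in(0,\infty)^d$ with $d\ge2$, define
\[
B=\log(1+u\,e_2(x))-\frac12\sum_i\log(1+x_i\hat x_i),\qquad \theta_i=\frac12\log\frac{ux_i}{\hat x_i}.
\]
In Lemmas~\ref{lem:convex} and~\ref{lem:compare}, primes mark the quantities that belong to a second pair $(u',x')$ or $(u',X')$.

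\begin{lem}\label{lem:convex}
We have $B\ge B'+\sum_im_i'(\theta_i-\theta_i')$. For $d\ge3$ the inequality is strict unless $\sqrt u\,x=\sqrt{u'}\,x'$.
\end{lem}
\begin{proof}
For $d=2$ both sides vanish, since $B=0$, $m_1=m_2$ and $\theta_1=-\theta_2$.

Let $d\ge3$ and $h_i=\log(\sqrt u\,x_i)$. Then $m=\nabla_h\log(1+e_2(\e^h))$ and
\begin{equation}\label{eq:logit}
\log\frac{m_i}{1-m_i}=\log(x_i\hat x_i)=h_i+\log T_1\big((\e^{h_j})_{j\ne i}\big),\qquad \theta_i=h_i-\frac12\log\frac{m_i}{1-m_i}.
\end{equation}
So $m$, $\theta$ and $B$ are functions of $h$ alone, and $dB=\sum_im_i\,d\theta_i$.

The matrix $\Sigma=\partial m/\partial h$ is the covariance matrix of the indicator vector of $A$. Let $V={\rm diag}(m_i(1-m_i))$. By \eqref{eq:logit} and Lemma~\ref{lem:contract}, all absolute row sums of $V^{-1}\Sigma-I$ are less than one. The eigenvalues of $V^{-1/2}\Sigma V^{-1/2}$ therefore lie in $(0,2)$. Hence both $\Sigma$ and
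\[
\partial\theta/\partial m=\Sigma^{-1}-\tfrac12V^{-1}
\]
are positive definite. As in every finite exponential family with nonsingular covariance, $h\mapsto m$ is a diffeomorphism from $\mathbb R^d$ onto the interior of the convex hull of the support. We may thus integrate along the segment $m'+sy$, where $y=m-m'$:
\[
B-B'-\sum_im_i'(\theta_i-\theta_i')=\int_0^1s\;y^{\sf T}\big(\Sigma^{-1}-\tfrac12V^{-1}\big)y\,ds .
\]
This is positive unless $m=m'$, that is, unless $h=h'$.
\end{proof}

We want to average this inequality using \eqref{eq:transport}, and for that we need integrability.

\begin{lem}\label{lem:tails}
Let $D$ be admissible and let $X$ be a nonzero solution of \eqref{eq:rde}. Then $u\nu>1$ and $\E[|\log X|;X>0]<\infty$. If $u<1$, then $X^2\le2u/(1-u)$ almost surely.
\end{lem}
\begin{proof}
Let $g$ be the generating function of $D^*$. Since $\nu>1$, it has a unique fixed point $p_0$ in $[0,1)$, and $g'(p_0)<1$. As $T_u(x)=0$ exactly when $x=0$, we have $\P(X=0)=p_0$. Fix $\beta\in(g'(p_0),1)$.

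By \eqref{eq:Tbounds}, if $T_u(x)>t$, then one coordinate exceeds $t/u-2/t$ and all others are below $2/t$. So for large $t$,
\[
\P(X>t)\le g'\big(\P(X<2/t)\big)\,\P(X>t/u-2/t)\le\beta\,\P(X>t/u-2/t).
\]
Iterating shows that $\E X^s<\infty$ for some $s\in(0,1)$. If $u<1$, it shows that $X$ is bounded. The same implication then gives $K\ge K/u-2/K$ for the essential supremum $K$ of $X$, which is the stated bound. In this case $u\nu>1$, because $0<\E X<u\nu\,\E X$; the last inequality is strict since $e_2>0$ with positive probability. For $u\ge1$ we have $u\nu>1$ trivially.

Let $S=X_1+\dots+X_{D^*}$. Jensen's inequality and admissibility give
\[
\E\log^+S\le s^{-1}\E\log(1+D^*\E X^s)<\infty .
\]
Put $a(t)=\P(0<X<1/t)$. By \eqref{eq:Tbounds}, $0<T_u(x)<1/t$ implies $e_1>t/2$ or $0<e_1<2/(ut)$. So for $t$ larger than some $t_0$,
\[
a(t)\le\P(S>t/2)+g\big(p_0+a(ut/2)\big)-g(p_0)\le\P(S>t/2)+\beta\,a(ut/2).
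\]
Integrating against $dt/t$ yields, for every $t_1>t_0$,
\[
(1-\beta)\int_{t_0}^{t_1}a(t)\frac{dt}t\le\int_{t_0}^\infty\P(S>t/2)\frac{dt}t+|\log(u/2)|<\infty .
\]
Thus the negative part of $\log X$ is integrable on $\{X>0\}$ as well.
\end{proof}

Since $1+ue_2(x)\le\prod_i(1+\sqrt u\,x_i)$, it follows that both terms in \eqref{eq:phi} are finite, and that
\begin{equation}\label{eq:phibound}
|\phi|\le\mu\sqrt u\,\E X+\mu(\E X)^2 .
\end{equation}

\begin{lem}\label{lem:compare}
Let $D$ be admissible, and let $X,X'$ be nonzero solutions of \eqref{eq:rde} with parameters $u,u'$. Unless $u=u'$ and $X\eqd X'$,
\begin{equation}\label{eq:compare}
\ell'\log(u/u')<\phi-\phi'<\ell\log(u/u').
\end{equation}
In particular, there is at most one nonzero solution for each $u$.
\end{lem}
\begin{proof}
The couplings of the two laws form a convex, weakly compact set. Applying $(T_u,T_{u'})$ to $D^*$ independent copies of a coupled pair maps this set continuously into itself. By the Schauder--Tychonoff theorem there is a fixed coupling $\xi=(X,X')$. The probability $\P(X=X'=0)$ is a fixed point of $g$ in $[0,1)$, so it equals $p_0$. Hence $X$ and $X'$ vanish together.

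Take $D$ independent copies of $\xi$, and apply Lemma~\ref{lem:convex} to the nonzero ones. Indices with $X_i\hat X_i=0$ have $m_i=m_i'=0$ and do not affect $B$ or $B'$. If fewer than two copies are nonzero, all terms vanish. We have $\E B=\phi$ and $\E B'=\phi'$. By \eqref{eq:transport},
\[
\E\sum_im_i'(\theta_i-\theta_i')=\frac\mu2\,\E\Big[\frac{X_1'X_2'}{1+X_1'X_2'}\Big(\log\frac u{u'}+\log\frac{X_1X_2'}{X_2X_1'}\Big);\,X_1X_2>0\Big]=\ell'\log\frac u{u'},
\]
because the second logarithm is antisymmetric, and integrable by Lemma~\ref{lem:tails}.

Thus $\phi-\phi'\ge\ell'\log(u/u')$. Since $\P(D\ge3)>0$, equality forces $\sqrt u\,X=\sqrt{u'}\,X'$ almost surely. The identity $\sqrt u\,T_u(x)=uT_1(\sqrt u\,x)$ and the fixed point property of $\xi$ then give $u=u'$ and $X=X'$. This proves the first inequality in \eqref{eq:compare}. The second follows by symmetry.
\end{proof}

For existence we add a fixed input $\eps$, which represents the option of ending a path:
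\begin{equation}\label{eq:soft}
X\eqd T_u(\eps,X_1,\dots,X_{D^*}).
\end{equation}

\begin{lem}\label{lem:tree}
Fix $u>0$, $\eps\in(0,1]$ and $\Delta$. In a rooted tree with at most $\Delta$ children per vertex, assign arbitrary values in $[0,\infty)$ to the vertices at depth $r$. Give each vertex of smaller depth the value $T_u(\eps,x_1,\dots,x_d)$, where the $x_i$ are the values of its children. As $r\to\infty$, the value at the root converges to a positive limit that depends only on the tree, uniformly over trees and assignments. In particular, \eqref{eq:soft} has a positive solution when $D$ is bounded.
\end{lem}
\begin{proof}
If some $x_i\ge\eps$, then $T_u(\eps,x)\le2/\eps$ by \eqref{eq:Tbounds}. Otherwise $T_u(\eps,x)\le u(\Delta+1)$. So after one step all values are at most a constant $K$. After two steps they are also at least $(1/(u\eps)+1+\Delta K)^{-1}$. On this compact range, Lemma~\ref{lem:contract} shows that each step contracts the maximum distance between logarithms by a fixed factor less than one. This gives the convergence. The limit on the Galton--Watson tree with offspring $D^*$ solves \eqref{eq:soft}.
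\end{proof}

The contraction factor is not uniform as $\eps\to0$. We must therefore exclude that the solutions escape to infinity or collapse to zero.

\begin{lem}\label{lem:stable}
Let $D_j\Rightarrow D$ with $D$ admissible, let $u_j\to u>0$, and let $\eps_j\to0$ with $\eps_j\ge0$. Let $X^j$ be a nonzero solution of \eqref{eq:soft} for $(D_j,u_j,\eps_j)$. Then $X^j$ converges in distribution to a solution of \eqref{eq:rde}, which is nonzero if $u\nu>1$.
\end{lem}
\begin{proof}
By Lemmas~\ref{lem:tails} and~\ref{lem:compare}, it suffices to treat a subsequence along which $X^j\to X$ in distribution on $[0,\infty]$.

\step{The limit is finite} Choose $K_j\to\infty$ so slowly that $\P(X^j>K_j)\to\P(X=\infty)$. Form $A$, $m_i$ and $\hat X_i^j$ as in \eqref{eq:m} from the vector $(\eps_j,X_1^j,\dots,X_{D_j}^j)$, where $\eps_j$ has index $0$. Put
\[
W_j=\sum_{i=1}^{D_j}m_i\one\{X_i^j>K_j\}-\sum_{i=1}^{D_j}m_i\one\{\hat X_i^j>K_j\}.
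\]
Both sums lie in $[0,2]$, and $\E W_j=0$ by \eqref{eq:transport}. By Skorokhod's theorem, along a further subsequence we may assume that almost surely $D_j\to D$, $X_i^j\to X_i$ and $\one\{X_i^j>K_j\}\to\one\{X_i=\infty\}$. Let $J=\{i\le D:X_i=\infty\}$.
\begin{itemize}
\item If $J$ is empty, all $\hat X_i^j$ stay bounded, so $W_j\to0$.
\item If $J=\{i\}$, then $\hat X_i^j$ stays bounded. So eventually $W_j$ is at least the mean of $|A\cap J|-|A\setminus J|$ over $A$. A pair $\{a,b\}$ that avoids $i$ has negligible weight compared with $\{a,i\}$. Hence $\liminf W_j\ge0$.
\item If $|J|\ge2$, the same comparison shows that $A$ is a pair inside $J$ with probability tending to one. The first sum tends to $2$, so $\liminf W_j\ge0$. If $|J|\ge3$, then also $\hat X_i^j\to0$ for all $i$ by \eqref{eq:Tbounds}, and $W_j\to2$.
\end{itemize}
Fatou's lemma gives $\P(|J|\ge3)=0$. Since $\P(D\ge3)>0$, the limit $X$ is finite. It solves \eqref{eq:rde} by continuity of $T_u(x)$.

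\step{The limit is nonzero if $u\nu>1$} Let $f(z)=z/(1+z)$ and $\bar u=\min\{u,1\}$. For $x\ne0$ and each $i$, \eqref{eq:Tbounds} gives
\[
\frac1{f(T_u(x))}\le(1+e_1-x_i)\Big(1+\frac1{ue_1}\Big)\le\frac{(1+e_1-x_i)^2(1+x_i)}{\bar u\,e_1}.
\]
Take reciprocals and average with weights $x_i/e_1$ to obtain
\[
f(T_u(x))\ge\bar u\sum_i\frac{f(x_i)}{(1+e_1-x_i)^2}.
\]
Apply this to \eqref{eq:soft}, drop the term of index $0$, take expectations and divide by $\E f(X^j)>0$:
\[
1\ge\bar u_j\,\E\Big[D_j^*\big(1+\eps_j+X_2^j+\dots+X^j_{D_j^*}\big)^{-2}\Big].
\]
If $X=0$, Fatou's lemma gives $\bar u\nu\le1$. As $\nu>1$, this means $u\nu\le1$.
\end{proof}

\head{Proof of Theorem \ref{thm:cavity}} Lemma~\ref{lem:tails} gives nonexistence for $u\le1/\nu$, and Lemma~\ref{lem:compare} gives uniqueness. Existence for $u>1/\nu$ follows from Lemmas~\ref{lem:tree} and~\ref{lem:stable} with $D_j=\min\{D,j\}$ and $\eps_j=1/j$.

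(i) By Lemma~\ref{lem:stable} with $\eps_j=0$, the law of $X(u)$ is continuous in $u$, and hence so is $\ell$. By \eqref{eq:compare}, on $(1/\nu,\infty)$ the function $\ell$ is strictly increasing and $d\phi/d\log u=\ell$. Now let $u\downarrow1/\nu$. The variables $X(u)$ are uniformly bounded by Lemma~\ref{lem:tails}. They tend to zero, by Lemmas~\ref{lem:stable} and~\ref{lem:tails} if $\nu<\infty$ and by the bound in Lemma~\ref{lem:tails} if $\nu=\infty$. So $\ell(u)\to0$, and $\phi(u)\to0$ by \eqref{eq:phibound}. Together with \eqref{eq:ell2} this proves (i).

(ii) For each $s>0$, the solution $X(s)$ for $D_j$ converges to that for $D$. Along indices where it is nonzero, this is Lemma~\ref{lem:stable}. If it is zero for infinitely many $j$, then $s\nu\le s\liminf\nu_j\le1$, so it is zero for $D$ too. Hence $\ell(s)$ converges. By Lemma~\ref{lem:tails} and \eqref{eq:phibound}, $\phi(u_0)=O(u_0)$ as $u_0\to0$, uniformly in $j$. Dominated convergence in $\phi(u)=\phi(u_0)+\int_{u_0}^u\ell(s)\,ds/s$ finishes the proof. \qed

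\head{Proof of Proposition \ref{prop:Z}} Removing an edge from $F$ changes its weight by a factor that is bounded in terms of $u$ and $\eps$. So deleting an edge of $G$ changes $\log Z_G(u,\eps)$ by at most a constant $C(u,\eps)$. Since the average degree converges, $G^\Delta$ misses at most $(\E[D;D>\Delta]+o(1))n$ edges of $G$. We can thus choose $\Delta=\Delta(\eps)\to\infty$ as $\eps\to0$ such that whp
\begin{equation}\label{eq:trunc}
|\log Z_G(u,\eps)-\log Z_{G^\Delta}(u,\eps)|\le\eps n .
\end{equation}

Choose $F\in\cF(G^\Delta)$ with probability proportional to $s^{v(F)}\eps^{b(F)}$. A vertex of degree $0$, $1$ or $2$ in $F$ then has weight $1$, $s\eps$ or $s$. Consider a vertex $o$ whose ball of radius $r$ is a tree, and condition on the edges of $F$ outside this ball. For $v\ne o$ in the ball, let $x_v$ be the total weight of the subtree of $v$ when the edge to its parent is present, divided by the total weight when it is absent. At depth $r$ this ratio is $s\eps$, $1/\eps$ or $0$. At a vertex of smaller depth, whose children have ratios $x$, it is
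\[
\frac{s\eps+s\,e_1(x)}{1+s\eps\,e_1(x)+s\,e_2(x)}=T_s(\eps,x).
\]
The root is covered with conditional probability $se_2(\eps,x)/(1+se_2(\eps,x))$. By Lemma~\ref{lem:tree}, the effect of the conditioning vanishes uniformly as $r\to\infty$. Local convergence now gives
\begin{equation}\label{eq:deriv}
\frac sn\,\frac{\partial}{\partial s}\log Z_{G^\Delta}(s,\eps)\pto\ell_\eps(s):=\E\,\frac{s\,e_2(\eps,X_1,\dots,X_{D^\Delta})}{1+s\,e_2(\eps,X_1,\dots,X_{D^\Delta})},
\end{equation}
where $X$ is the solution of \eqref{eq:soft} for $(D^\Delta,s,\eps)$ from Lemma~\ref{lem:tree}. Both sides lie in $[0,1]$. By Lemma~\ref{lem:stable} and \eqref{eq:ell2}, $\ell_\eps(s)\to\ell(s)$ as $\eps\to0$.

A set $F$ is determined by the edges it uses at each vertex. With $d_v$ the degrees of $G$, it follows that
\[
0\le\log Z_{G^\Delta}(u_0,\eps)\le\sum_v\log(1+u_0d_v^2)\le\sqrt{u_0}\sum_vd_v .
\]
Integrate \eqref{eq:deriv} against $ds/s$ over $[u_0,u]$, and take first $u_0$ and then $\eps$ small. The proposition follows from \eqref{eq:trunc} and Theorem~\ref{thm:cavity}(i). \qed

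\head{Proof of Lemma \ref{lem:join}} (i) Form $Q=\lfloor M/L\rfloor$ disjoint blocks of $L$ consecutive vertices. The first $\lceil\zeta L\rceil$ vertices of a block are its head, and the last $\lceil\zeta L\rceil$ are its tail. Draw an arc from one block to another if $R$ joins the tail of the first to the head of the second.

Consider two disjoint families, each of at least $\zeta Q$ blocks. The tails of the first and the heads of the second each contain at least $\zeta^2M/2$ vertices. Reveal the edges of $R$ one by one. Each of the first $\min\{\eta,\zeta^2/8\}M$ edges joins these two sets with conditional probability at least $\zeta^4/8$. So the probability that there is no arc from the first family to the second is at most $\e^{-cM}$, with $c=c(\eta,\zeta)>0$. There are at most $4^Q$ pairs of families. For large $L_0$, with probability $1-o(1)$ every pair has an arc.

On this event take any $P'$, and discard the blocks that contain a deleted edge. Run depth-first search on the other blocks. At some moment the finished blocks and the unvisited blocks are equally many. There is no arc from the former to the latter, so each set has fewer than $\zeta Q$ blocks. The search stack is then a directed path of at least $(1-2\zeta)Q-\zeta M/L$ blocks. Traversing each of them from head to tail uses at least $L-2\lceil\zeta L\rceil$ of its edges. For large $L_0$ and $M$, this is the required path.

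(ii) Consider the quadruples $i<a<b<j$ with
\[
i\le\zeta M/3,\qquad a-i\le M/4,\qquad 2\le b-a\le\zeta M/3,\qquad j=i+(b-a)+k-2 .
\]
There are order $M^3$ of them, and all have $j\le M$. If $ab$ and $ij$ belong to $R$, then $i,\dots,a,b,\dots,j$ is a $k$-cycle. Any $r\le4$ disjoint pairs belong to $R$ with probability $(1+O(1/M))(2\eta/M)^r$, while two distinct pairs that intersect never do. A given pair occurs as $ab$ or $ij$ in $O(M)$ quadruples. The number of quadruples with $ab,ij\in R$ therefore has mean of order $M$ and variance $O(M)$. Chebyshev's inequality completes the proof. \qed

\section{Remaining proofs for sublinear lengths}\label{sec:proofsub}

\noindent{\bf Proof of Proposition \ref{prop:Psi}.} Since $\chi$ decreases, $\Psi$ is nonincreasing. It is positive, because $\cQ_t$ contains the uniform density on a large square. It is continuous at $0$, because every $q\in\cQ_0$ lies in $\cQ_t$ for small $t$ and $\cE_t(q;w)\uparrow\cE_0(q;w)$ as $t\downarrow0$.

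Let $w_\infty(r,s)=(rs)^{-1/\alpha}$. Dilating both coordinates by $t$ gives
\begin{equation}\label{eq:scale}
t^{2/\alpha-1}\Psi(t)=\sup_{q\in\cQ_1}\exp\cE_1\big(q;\min\{t^{2/\alpha},w_\infty\}\big).
\end{equation}
The right-hand side is nondecreasing in $t$. As $\Psi$ is nonincreasing, and finite by the next paragraph, it is continuous on $(0,\infty)$.

Since the marginals of $q$ agree, Jensen's inequality and \eqref{eq:eigen} give
\[
\cE_0(q;w)=\iint q\log\frac{w(r,s)\bar q(r)\sqrt{r/s}}{q(r,s)}\le\log\iint w(r,s)\bar q(r)\sqrt{r/s}\,dr\,ds=\log\lambda .
\]
Conversely, let $q$ be proportional to $w(r,s)/\sqrt{rs}$ on $[1/K,K]^2$ and zero elsewhere. Its block averages are step densities that approximate it uniformly. Its marginal is proportional to $\lambda_K(r)/r$, where $\lambda_K(r)=\int_{r/K}^{rK}w(1,z)z^{-1/2}dz$, and $\cE_0(q;w)=\int\bar q\log\lambda_K$. We have $\lambda_K\le\lambda$, and $\lambda_K(K^y)\to\lambda$ for $|y|<1$ as $K\to\infty$. So $\cE_0(q;w)\to\log\lambda$, and $\Psi(0)=\lambda$.

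By \eqref{eq:scale} and monotone convergence, it remains to show that
\begin{equation}\label{eq:kappa}
\sup_{q\in\cQ_1}\cE_1(q;w_\infty)=\log\kappa .
\end{equation}
Since $w_\infty$ is a product, the best $q$ with a given marginal is $\bar q(r)\bar q(s)$. Let $\mathsf h$ be the binary entropy function. Using $z\chi(z)=-(1-z)\log(1-z)-z$, for this $q$ and any $a>0$ we get
\[
\cE_1(q;w_\infty)=\int_0^\infty\big[\mathsf h(\bar q(r))+\bar q(r)\log y(r)\big]dr+\frac2\alpha\log a-1,\qquad y(r)=(ar)^{-2/\alpha}.
\]
The integrand is at most $\log(1+y)$, with equality for $\bar q=y/(1+y)$. Take $a=(\pi\alpha/2)/\sin(\pi\alpha/2)$. Then $\int y/(1+y)\,dr=1$, and integration by parts gives $\int\log(1+y)\,dr=2/\alpha$. This proves the upper bound in \eqref{eq:kappa}. To approach it with step functions, take $\bar q=y/(1+y)$, spread its mass beyond $K$ uniformly over $(K,2K]$, and form block averages. The first operation changes the integral by $O(K^{1-2/\alpha}\log K)$, which tends to zero. \qed

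\head{Proof of Theorem \ref{thm:sub}} By passing to subsequences we may assume that $k/\Lambda\to t\in[0,\infty]$. For a step density, let $q_{ab}$ be the mass of $I_a\times I_b$, let $q_a=\sum_bq_{ab}$, and let $w_{ab}$ be the infimum of the kernel on $I_a\times I_b$. Define
\[
\widehat\cE_t(q)=\sum_{a,b}q_{ab}\Big[\log\frac{w_{ab}\,|I_b|\,q_a}{q_{ab}}+\chi\Big(\frac{tq_a}{|I_a|}\Big)\Big].
\]
For both kernels $w$ and $w_\infty$ we have $\widehat\cE_t\le\cE_t$, and $\widehat\cE_t\to\cE_t$ as the partition is refined. Comparing a sum with an integral gives
\begin{equation}\label{eq:falling}
\log(i)_j=j\log i+j\chi(j/i)+O(\log n),\qquad 1\le j\le i\le n .
\end{equation}

\step{Upper bound} For $t=0$, use \eqref{eq:first}, Markov's inequality and Proposition~\ref{prop:Psi}. Let $t>0$ and fix a small $\zeta>0$. Label the vertices so that $r_1\le\dots\le r_n$. By Chernoff's bound, whp $r_i\ge(1-\zeta)i$ for all $i\ge\log n$. We condition on such weights.

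Split $\{1,\dots,n\}$ into $O(\log n)$ blocks of consecutive integers, in each of which the largest element is at most $1+\zeta$ times the smallest. Let block $a$ have size $n_a$, and let $I_a$ be the union of the intervals $((i-1)/\Lambda,i/\Lambda]$ over its elements $i$. By \eqref{eq:w}, an edge between blocks $a$ and $b$ has probability at most $\e^{O(\zeta)}w_{ab}$, provided both labels are at least $\log n$. A cycle has at most $2\log n$ other edges, and these have probability at most $1\le\mu n\,w_{ab}$.

Classify rooted oriented $k$-cycles by the numbers $k_{ab}$ of steps from block $a$ to block $b$. There are $\e^{O(\log^3n)}$ classes. Put $k_a=\sum_bk_{ab}=\sum_bk_{ba}\le n_a$. A sequence of blocks is determined by its first term and the ordered list of successors of each block. So a class contains at most $O(\log n)\prod_{a,b}(k_a/k_{ab})^{k_{ab}}$ such sequences, and each is realized by $\prod_a(n_a)_{k_a}$ sequences of vertices. The masses $q_{ab}=k_{ab}/k$ define a density $q\in\cQ_{k/\Lambda}$. By \eqref{eq:falling}, the expected number of cycles in the class is at most
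\[
\Lambda^k\exp\big\{k\,\widehat\cE_{k/\Lambda}(q)+O(\zeta k)+O(\log^2n)\big\}.
\]
Since $k$ is at least a power of $n$, the conditional expectation of $N_k$ is at most $(\Lambda\Psi(k/\Lambda))^k\e^{O(\zeta k)}$. Markov's inequality gives the upper bound.

\step{Lower bound} Let $\zeta>0$ be small. We choose the kernel and four parameters as follows:
\[
\begin{array}{llllll}
t<\infty:& w,& t'=t,& m=\Lambda,& d=\Lambda,& M=k-1;\\[1mm]
t=\infty:& w_\infty,& t'=1,& m=k,& d=k(\Lambda/k)^{2/\alpha},& M=\lceil(1+10\zeta)k\rceil .
\end{array}
\]
In the second case $d=(n/k)^{2/\alpha-1}/\mu$, so $d\to\infty$ in both cases. Fix $q\in\cQ_{t'}$ on $(0,K]^2$ together with a partition, and write $\widehat\cE=\widehat\cE_{t'}(q)$. By Proposition~\ref{prop:Psi} and \eqref{eq:kappa}, it suffices to show that whp
\begin{equation}\label{eq:goal}
N_k\ge d^k\exp\big\{k\widehat\cE-O(\zeta\log(1/\zeta))k\big\}.
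\end{equation}
Constants may depend on $q$ and the partition. By first mixing $q$ with a small multiple of the uniform density on a large square, we may assume that all $q_{ab}>0$ and $t'q_a<|I_a|$.

Let $V_a=\{i:r_i/m\in I_a\}$. We condition on weights with $|V_a|\sim m|I_a|$, which holds whp. By \eqref{eq:w}, for large $n$ the edges between $V_a$ and $V_b$ have probability at least $dw_{ab}/m$. We may therefore assume that $G$ contains independent graphs $G_0,R_1,R_2$ on $\bigcup_aV_a$. Here $G_0$ has edge probabilities $p_{ab}=(1-\zeta)dw_{ab}/m$, and $R_1,R_2$ have edge probability $1/m$.

We count paths by means of a random walk. Let $\omega_1,\dots,\omega_M$ be an independent stationary Markov chain with transition probabilities $q_{ab}/q_a$. Whp it makes $Mq_{ab}+o(M)$ transitions from $a$ to $b$, for all $a,b$; otherwise we abandon the attempt. Choose $v_1,\dots,v_M$ in turn. Let $U_i$ be the set of vertices of $V_{\omega_i}$ that are unvisited before step $i$. Its size is of order $m$ when $\zeta$ is small. If $v_{i-1}$ has at least $(1-\zeta)p_{\omega_{i-1}\omega_i}|U_i|$ neighbors in $U_i$ in the graph $G_0$, let $v_i$ be a uniform one of them. Otherwise, and also for $i=1$, \emph{jump} to a uniform vertex of $U_i$. Let $F$ be the set of edges traversed, so that $J=M-|F|$ is the number of jumps.

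No pair of vertices is examined twice. By Chernoff's bound, each step after the first is therefore a jump with probability at most $\e^{-cd}$, for some $c=c(\zeta)>0$.

Now fix $G_0$. A given trajectory with $J$ jumps has probability at most
\[
\P(\omega)\,\prod_{i=1}^M\frac1{|U_i|}\prod_{i\text{ not a jump}}\frac1{(1-\zeta)p_{\omega_{i-1}\omega_i}}\le d^{-M}\e^{-M\widehat\cE+O(\zeta M)}\Big(\frac{Cd}m\Big)^J .
\]
Here we used $\log\P(\omega)=M\sum q_{ab}\log(q_{ab}/q_a)+o(M)$. We also applied \eqref{eq:falling} to $\prod_i|U_i|=\prod_a(|V_a|)_{M_a}$, where $M_a\sim Mq_a$ is the number of visits to $V_a$. A trajectory is determined by $F$ and the ordered list of its $J$ landing points, for which there are $(O(m))^J$ choices. Hence a given $F$ is produced with probability at most
\begin{equation}\label{eq:Fprob}
d^{-M}\e^{-M\widehat\cE+O(\zeta M)}(C'd)^J .
\end{equation}

Suppose that $t<\infty$. Then $J=1$ whp. So whp $G_0$ is such that the walk produces a path on $k-1$ vertices with probability at least $1/2$. By \eqref{eq:Fprob} and $\log d=o(k)$, there are at least $d^k\e^{k\widehat\cE-O(\zeta k)}$ such paths. There are order $\Lambda$ vertices with $r_i/m\in(K,K+1]$, and their edges to $\bigcup_aV_a$ have probability bounded below. So whp every two vertices of $\bigcup_aV_a$ have a common neighbor among them. Each path thus extends to a $k$-cycle, and a cycle arises from at most $k$ paths. This proves \eqref{eq:goal}.

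Suppose that $t=\infty$, and put $L=\lceil\sqrt d\,\rceil$. Since $d\to\infty$ and $d\le M$, whp $J\le\zeta M/L$, and then $(C'd)^J=\e^{o(k)}$. Apply the two parts of Lemma~\ref{lem:join} to the list $v_1,\dots,v_M$, using $R_1$ and $R_2$ as in Step 3 of the proof of Theorem~\ref{thm:linear}. Whp this gives a $k$-cycle with at most $M/L+2$ edges outside $F$. So whp the graphs are such that the walk succeeds in this sense with probability at least $1/2$. By \eqref{eq:Fprob}, at least $d^M\e^{k\widehat\cE-O(\zeta k)}$ sets $F$ then lead to a cycle.

It remains to bound how many of them lead to the same cycle. The edges of the cycle outside $F$ can be chosen in $\e^{o(k)}$ ways. The set $F$ has at most $s=M-k+M/L+2$ edges outside the cycle, and whp $G_0$ has $O(dk)$ edges. As $s\sim10\zeta k$ and $(\log d)/L\to0$, these edges can be chosen in at most
\[
\big(O(dk)/s\big)^s\le d^{M-k}\exp\{O(\zeta\log(1/\zeta))k\}
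\]
ways. Dividing gives \eqref{eq:goal}. \qed

\end{document}
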